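\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsfonts,amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\numberwithin{equation}{section}

\newcommand{\WR}{\mathcal{WR}}
\renewcommand{\L}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\V}{\mathcal V}
\newcommand{\sR}{\mathscr R}
\newcommand{\sS}{\mathscr S}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\ca}{\curvearrowright}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\EL}{EL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\id}{id}

\title{Property (T) equivalence relations containing any prescribed p.m.p.\ equivalence relation}
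\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Combining wreath-like product groups with a Baire category argument, we prove that every countable probability measure preserving equivalence relation on a non-atomic standard space is contained in an ergodic equivalence relation with property (T) on the same space. The larger relation can be taken to have cost one and to give rise to a property (T) II$_1$ factor. It is generated by an action of one fixed hyperbolic Kazhdan group $G$, which has a free subgroup $\F_\infty$ such that every measure preserving action of $\F_\infty$ on the space extends to $G$. This answers a question of Chifan, Drimbe and Ioana \cite{CDI23}.
\end{abstract}

\section{Introduction}

By work of Olshanskii \cite{Ols95} and Delzant \cite{Del96}, every countable group embeds into a quotient of any given non-elementary hyperbolic group. Since some hyperbolic groups have Kazhdan's property (T), every countable group is a subgroup of a property (T) group. Property (T) was extended to countable probability measure preserving (p.m.p.) equivalence relations by Zimmer \cite{Zim81}, and to II$_1$ factors by Connes and Jones \cite{CJ85}. One can ask whether the same universality holds in these settings.

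For II$_1$ factors it does. Chifan, Drimbe and Ioana \cite{CDI23} proved that every separable tracial von Neumann algebra embeds into a property (T) II$_1$ factor. For equivalence relations they obtained a stabilized statement \cite[Theorem D]{CDI23}. If $\sR$ is a countable p.m.p.\ equivalence relation on $X$ and $\Delta_Y$ is the equality relation on a non-atomic space $Y$, then $\sR\times\Delta_Y$ is contained in an ergodic property (T) relation on $X\times Y$. They left open the following problem: \emph{Is every countable p.m.p.\ equivalence relation contained in an ergodic countable p.m.p.\ equivalence relation with property (T)?}

The auxiliary space $Y$ is essential to their argument, in which $\sR$ acts on one coordinate of an infinite power of $X$ and the other coordinates hold commuting copies of $\sR$. A general ergodic relation leaves no such room. To our knowledge, \cite[Theorem D]{CDI23} has remained the best result on this problem. The goal of this paper is to give a positive answer.

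\subsection{Main results}

We first recall the groups on which our construction is based \cite{CIOS23a}. Given groups $A$ and $B$, one writes $W\in\WR(A,B)$, and calls $W$ a (regular) \emph{wreath-like product}, if there is an exact sequence
\begin{equation}\label{ext}
1\rightarrow\bigoplus_{b\in B}A_b\rightarrow W\stackrel{\kappa}{\rightarrow}B\rightarrow1
\end{equation}
with $A_b\cong A$ and $wA_bw^{-1}=A_{\kappa(w)b}$ for all $w\in W$ and $b\in B$. Unlike ordinary wreath products with $A$ nontrivial and $B$ infinite, such groups can have property (T).

Chifan and Lim \cite{CL25} recently found property (T) group factors whose Jones index set is $\N$. To produce the subfactors, they use the fact that a Kazhdan wreath-like product can be built around any prescribed countable group, which in their case appears as the outer automorphism group \cite{CIOS23b}. We use the same freedom, placing the prescribed group in the base as in \cite{CDI23}. The new point is that the prescribed group is chosen to surject onto the wreath-like product itself. The resulting self-similarity leads to our first result. Here $\Aut(X,\mu)$ is the group of measure preserving transformations of $(X,\mu)$, modulo null sets.

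\begin{main}\label{A}
There exist a torsion-free hyperbolic group $G$ with property (T) and a sequence $(g_n)_{n\in\N}$ in $G$ for which the following holds.

For every non-atomic standard probability space $(X,\mu)$ and every sequence $(\varphi_n)_{n\in\N}$ in $\Aut(X,\mu)$, there is a homomorphism $\alpha:G\rightarrow\Aut(X,\mu)$ such that $\alpha(g_n)=\varphi_n$ for all $n\in\N$.

In particular, every countable subgroup of $\Aut(X,\mu)$ is contained in a subgroup with property (T).
\end{main}

This should be compared with co-induction, which extends an action of a subgroup only after enlarging the space. The theorem also shows that every countable subset of $\Aut(X,\mu)$ lies in a finitely generated subgroup. Such statements were proved by Galvin \cite{Gal95} for infinite symmetric groups and by Le Roux and Mann \cite{LM18} for groups of homeomorphisms. For $\Aut(X,\mu)$, the closest result we know is the uncountable strong cofinality established in \cite{DHU08}.

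The proof has two parts. In Section \ref{Sec:bg} we show that every transformation of a product $X_1\times X_2\times X_3$ is a product of $21$ transformations, each acting only on $X_1\times X_2$ or only on $X_2\times X_3$. Each factor therefore leaves a coordinate unused, which supplies the room that was missing. A counting argument shows that no bound of this kind holds for finite sets. Our proof uses distant coordinates as a workspace with unknown initial content, an idea familiar from catalytic computation \cite{BCKLS14}.

In Section \ref{Sec:T} we place all these factors in one Kazhdan group. A wreath-like product gives a property (T) group of transformations which contains two smaller copies of itself. We combine it with an elementary matrix group, which has property (T) by \cite{EJ10}, and a projection argument shows that the group they generate has property (T). That argument is in the spirit of Shalom \cite{Sha06} and Mimura \cite{Mim15}. Elementary matrix groups were also used recently in \cite{CDI26} to obtain Kazhdan groups with arbitrarily long direct product decompositions.

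From this construction we obtain the solution of the problem above. We denote by $\L(\sR)$ the von Neumann algebra of $\sR$ \cite{FM77}.

\begin{main}\label{B}
Let $\sR$ be a countable p.m.p.\ equivalence relation on a non-atomic standard probability space $(X,\mu)$. Then $\sR$ is contained in an ergodic countable p.m.p.\ equivalence relation $\sS$ on $(X,\mu)$ which has property (T) and cost one, and such that the II$_1$ factor $\L(\sS)$ has property (T).

Moreover, if $\sR$ is ergodic, then $\L(\sR)\subseteq\L(\sS)$ is an irreducible inclusion of factors with common Cartan subalgebra $L^\infty(X)$.
\end{main}

The relations on $X\times Y$ found in \cite{CDI23} also have trivial outer automorphism and fundamental groups. We do not compute these invariants for $\sS$, and it would be interesting to know whether they can be prescribed. We also do not know whether, for suitable elements $g_n$, Theorem \ref{A} holds for every non-elementary hyperbolic group $G$.

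\section{Preliminaries}

Probability spaces are standard, actions on them preserve the measure, and null sets are neglected. Products carry the product measure and compact groups carry the Haar measure. We write $\Aut(X)$ for $\Aut(X,\mu)$. With the weak topology, this is a Polish group \cite[Section 1]{Kec10}.

\subsection{Groups with property (T)}

We need the following known facts. Recall that $\EL_3(R)$ is the group generated by the elementary matrices $e_{ij}(r)$, where $i\neq j$ and $r\in R$.

\begin{thm}\label{facts}
The following hold:
\begin{enumerate}
\item \cite[Theorem 1.1]{EJ10} If $R$ is a finitely generated associative ring with unit, then $\EL_3(R)$ has property (T).
\item \cite{Sha00,OW07,Cor05} Every countable property (T) group is a quotient of a torsion-free hyperbolic group with property (T).
\item \cite[Section 1.1]{BHV08} If $\Gamma$ has property (T) and $\varepsilon>0$, then there are a finite set $F\subseteq\Gamma$ and $\delta>0$ such that, in any unitary representation, every $(F,\delta)$-invariant unit vector is within $\varepsilon$ of its projection onto the $\Gamma$-invariant vectors.
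\end{enumerate}
\end{thm}

A group generated by two Kazhdan subgroups need not have property (T). The next lemma gives a sufficient condition.

\begin{lem}\label{criterion}
Let $G$ be generated by two countable subgroups $\Lambda$ and $P$ with property (T). Let $\lambda_0,\lambda_1\in\Lambda$ and put $P_a=\lambda_aP\lambda_a^{-1}$. Assume that $P_0,P_1\subseteq P$, and that the centralizers of $P_0$ and of $P_1$ in $\Lambda$ together generate $\Lambda$. Then $G$ has property (T).
\end{lem}

\begin{proof}
Let $\pi$ be a unitary representation of $G$ with almost invariant vectors. Denote by $p$ and $p_a$ the projections onto the vectors fixed by $P$ and by $P_a$. By Theorem \ref{facts} (3), there is a unit vector $\xi_0$ which is within $1/4$ of $p\xi_0$ and within $1/4$ of a $\Lambda$-invariant vector $\xi$. Then $\|p\xi\|\geq1/2$.

Since $p_a=\pi(\lambda_a)p\pi(\lambda_a)^*$ and $\xi$ is $\Lambda$-invariant, we have $\|p_a\xi\|=\|p\xi\|$. Since $P_a\subseteq P$, we also have $p\leq p_a$. Hence $p_a\xi=p\xi$ for $a=0,1$.

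If $\lambda\in\Lambda$ centralizes $P_a$, then $\pi(\lambda)$ commutes with $p_a$ and fixes $\xi$, so it fixes $p_a\xi=p\xi$. Such elements generate $\Lambda$. Thus the nonzero vector $p\xi$ is fixed by both $\Lambda$ and $P$.
\end{proof}

\subsection{Construction of actions from wreath-like products}

Our source of Kazhdan wreath-like products is the following theorem.

\begin{thm}[{\cite[Theorem 2.7]{CIOS23b}}]\label{WR}
Let $H$ be a non-elementary hyperbolic group and $A$ a finitely generated group. Then $H$ has a quotient $W\in\WR(A,B)$, for some non-elementary hyperbolic group $B$.
\end{thm}

Actions of the base give rise to actions of $W$. The cocycle used for this appears in \cite[Section 2]{CDI23}.

\begin{lem}\label{induce}
Let $A,B$ be countable groups and $W\in\WR(A,B)$. There are homomorphisms $\iota_b:A\rightarrow W$, $b\in B$, and a rule assigning to each p.m.p.\ action $A\ca Z$ a p.m.p.\ action $W\ca Z^B$, such that:
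\begin{enumerate}
\item $\iota_b(a)$ acts as $a$ on the coordinate $b$ and fixes all other coordinates;
\item if $Z\rightarrow Z'$ is an $A$-equivariant measure preserving map, then the product map $Z^B\rightarrow(Z')^B$ is $W$-equivariant.
\end{enumerate}
\end{lem}

\begin{proof}
In the notation of \eqref{ext}, identify $A$ with $A_e$ and let $\pi:\bigoplus_bA_b\rightarrow A_e$ be the projection. Choose $k_b\in W$ with $\kappa(k_b)=b$, and set
$$c(w,b)=\pi\big(k_{\kappa(w)b}^{-1}\,w\,k_b\big).$$
Then $c(ww',b)=c(w,\kappa(w')b)\,c(w',b)$. Hence the formula $(w\cdot z)_{\kappa(w)b}=c(w,b)\cdot z_b$ defines a p.m.p.\ action, and it satisfies (2).

Put $\iota_b(a)=k_bak_b^{-1}$. As $k_{b'}^{-1}\iota_b(a)k_{b'}\in A_{(b')^{-1}b}$, the element $c(\iota_b(a),b')$ equals $a$ if $b'=b$ and is trivial otherwise. This gives (1).
\end{proof}

Theorem \ref{WR} requires a finitely generated base. To encode a sequence of transformations by two of them, we use a device of B.~H.~Neumann and H.~Neumann \cite{NN59}.

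\begin{lem}\label{neumann}
There is a sequence $(w_n)_{n\geq1}$ in the free group $\F_2$ with the following property. For every probability space $C$ and every sequence $(\psi_n)_{n\geq1}$ in $\Aut(C)$, there is a p.m.p.\ action $\F_2\ca C^{\Z\times\Z}$ in which $w_n$ acts as $\psi_n$ on the coordinate $(0,0)$ and fixes all other coordinates.
\end{lem}

\begin{proof}
Write $[x,y]=xyx^{-1}y^{-1}$. On $C^\Z$, let $\sigma$ be the shift moving the coordinate $k$ to $k+1$, and let $\widehat\psi_n$ apply $\psi_n$ to every coordinate $k\geq0$. Then $[\widehat\psi_n,\sigma]$ applies $\psi_n$ to the coordinate $0$ and fixes the others.

Let $u,v$ be the free generators of $\F_2$. On $(C^\Z)^\Z$, let $v$ act by the shift moving $i$ to $i+1$. Let $u$ act by $\sigma$ on the coordinate $1$, by $\widehat\psi_n$ on the coordinate $2^n$ for $n\geq1$, and trivially elsewhere. The elements $v^{-2^n}uv^{2^n}$ and $v^{-1}uv$ act coordinatewise, and trivially outside $\{2^l-2^n\mid l\geq0\}$ and $\{2^k-1\mid k\geq0\}$, respectively. These two sets meet only at $0$, where the two elements act by $\widehat\psi_n$ and $\sigma$. So we can take $w_n=[v^{-2^n}uv^{2^n},v^{-1}uv]$.
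\end{proof}

\section{Bounded generation of the group of measure preserving transformations}\label{Sec:bg}

In this section $X=X_1\times X_2\times X_3$, where the $X_i$ are non-atomic. We put $\G=\Aut(X)$ and consider the closed subgroups
$$\G_{12}=\Aut(X_1\times X_2)\times\id_{X_3},\qquad \G_{23}=\id_{X_1}\times\Aut(X_2\times X_3).$$
Our aim is the following theorem.

\begin{thm}\label{bg}
We have $\G=\G_{23}(\G_{12}\G_{23})^{10}$.
\end{thm}

We identify each $X_i$ with $\{0,1\}^\N$, carrying the uniform product measure, and refer to the entries as bits. The \emph{$m$-head} $\omega_m(x)$ of $x\in X$ consists of the first $m$ bits of each of $x_1,x_2,x_3$. It takes values in $\Omega_m=(\{0,1\}^m)^3$, and the fibers of $\omega_m$ are called \emph{$m$-cells}. For $g\in\G$ put
$$d_m(g)=\mu(\{x\mid\omega_m(gx)\neq\omega_m(x)\}).$$
The open sets $\V(m,\varepsilon)=\{g\in\G\mid d_m(g)<\varepsilon\}$ decrease as $m$ grows, and they form a neighborhood basis of the identity. Let $\K_m=\{g\in\G\mid d_m(g)=0\}$ be the subgroup preserving every $m$-cell. For a measurable set $E$, let $\G_E$ be the subgroup of elements equal to the identity outside $E$.

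We say that $g$ has \emph{level $m$} if it applies a permutation of $\Omega_m$ to the $m$-head and fixes all other bits. Such an element normalizes $\K_m$, and it has level $M$ for every $M\geq m$. By Halmos's weak approximation theorem \cite{Hal56}, the elements of finite level are dense in each of $\G$, $\G_{12}$ and $\G_{23}$. Applying that theorem in each cell shows that they are also dense in $\K_m$.

\begin{lem}\label{dense}
The set $\G_{23}\G_{12}\G_{23}$ is dense in $\G$.
\end{lem}

\begin{proof}
Let $g$ have level $M$. Let $h\in\G_{23}$ exchange the first $M$ bits of $x_3$ with the bits $M+1,\ldots,2M$ of $x_2$. Then $hgh\in\G_{12}$, so $g\in h\G_{12}h$.
\end{proof}

Next we study small perturbations of a given product. The following lemma is the main step.

\begin{lem}\label{control}
Let $g_1,g_3,g_5\in\G_{23}$ and $g_2,g_4\in\G_{12}$ have level $m$, and put $\gamma=g_1\cdots g_5$. Then $\gamma\K_m$ is contained in the closure of the set of products
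\begin{equation}\label{five}
(g_1h_1)(g_2h_2)(g_3h_3)(g_4h_4)(g_5h_5),\qquad h_1,h_3,h_5\in\G_{23}\cap\K_m,\quad h_2,h_4\in\G_{12}\cap\K_m.
\end{equation}
\end{lem}

\begin{proof}
By density, it suffices to approximate $\gamma k$ when $k\in\K_m$ has finite level. Take any $M>m$ such that $k$ has level $M$. Write the $M$-head of $x$ as $(\omega,u)$, where $\omega=\omega_m(x)$, $u=(u_1,u_2,u_3)$, and $u_i$ consists of the bits $m+1,\ldots,M$ of $x_i$. Then $k$ acts by $(\omega,u)\mapsto(\omega,\psi_\omega(u))$ for certain permutations $\psi_\omega$.

We will construct a product \eqref{five} which sends every point with $M$-head $(\omega,u)$ to a point with $M$-head $(\gamma\omega,\psi_\omega(u))$. This product then lies in $\gamma k\K_M$. As $M$ can be arbitrarily large, the lemma will follow.

The $h_j$ do not change the $m$-head, and the $g_j$ change nothing else. So when $h_j$ is applied, the $m$-head is $\omega^{j}=g_{j+1}\cdots g_5\,\omega$. Let $Q=(\{0,1\}^m)^2$ and define maps $q_2,q_3,q_4:\Omega_m\rightarrow Q$ by
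$$q_4(\omega)=(\omega^4_1,\omega^4_2),\qquad q_3(\omega)=(\omega^3_2,\omega^3_3),\qquad q_2(\omega)=(\omega^2_1,\omega^2_2).$$
Thus $q_j(\omega)$ is the part of the current $m$-head on which $h_j$ is allowed to depend.

\begin{claim}\label{sep}
Both $q_4$ and $q_2$ are injective on every fiber of $q_3$.
\end{claim}

\noindent\emph{Proof of Claim \ref{sep}.} We have $\omega^3=g_4\omega^4$ with $g_4\in\G_{12}$, so $q_4(\omega)$ determines $(\omega^3_1,\omega^3_2)$. Together with $q_3(\omega)$, it therefore determines $\omega^3$ and hence $\omega$. Similarly, $\omega^2=g_3\omega^3$ with $g_3\in\G_{23}$, so $q_3(\omega)$ determines $(\omega^2_2,\omega^2_3)$. Together with $q_2(\omega)$, it determines $\omega^2$ and hence $\omega$. \hfill$\blacksquare$

\medskip
Among the bits of $x_2$ beyond position $M$, choose pairwise disjoint blocks: one block $Z$ of length $M-m$ and, for each $q\in Q$, a block $Z_q$ of length $3(M-m)$. We define the $h_j$ as follows.
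\begin{enumerate}
\item $h_5=h_1$ exchanges the block occupied by $u_3$ with $Z$.
\item $h_4=h_2$ reads the first $m$ bits of $x_1$ and of $x_2$, which form an element $q\in Q$. It then exchanges $Z_q$ with the concatenation of the blocks occupied by $u_1$ and $u_2$ and the block $Z$.
\item $h_3$ reads the first $m$ bits of $x_2$ and of $x_3$, which form an element $q'\in Q$. By Claim \ref{sep} we can fix a permutation $\pi_{q'}$ of $Q$ such that $\pi_{q'}(q_4(\omega))=q_2(\omega)$ for all $\omega\in q_3^{-1}(q')$. For each such $\omega$, the map $h_3$ applies $\psi_\omega$ to the content of $Z_{q_4(\omega)}$; these blocks are distinct, again by Claim \ref{sep}. It then moves the content of $Z_q$ to $Z_{\pi_{q'}(q)}$, for every $q\in Q$.
\end{enumerate}
Each $h_j$ permutes the possible values of finitely many bits and so preserves the measure. By construction, each belongs to the group required in \eqref{five}.

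Start from a point with $M$-head $(\omega,u)$. After $h_5$ and $h_4$, the block $Z_{q_4(\omega)}$ contains $u$. After $h_3$, the block $Z_{q_2(\omega)}$ contains $\psi_\omega(u)$. Finally, $h_2$ and $h_1$ move $\psi_\omega(u)$ into the positions originally occupied by $u$. The resulting $M$-head is $(\gamma\omega,\psi_\omega(u))$, as desired.
\end{proof}

The subgroup $\K_m$ is not open, so we must also treat elements which change the $m$-head on a small set.

\begin{lem}\label{leak}
Let $m,l\geq1$, and let $E\subseteq X$ be the set where the bits $m+1,\ldots,m+l$ of $x_2$ all vanish. Then the following hold:
\begin{enumerate}
\item $\V(m,2^{-l-3m})\subseteq\K_m\G_E\K_m$.
\item Let $g_1,g_3\in\G_{23}$ and $g_2\in\G_{12}$ have level $m$. Then $g_1g_2g_3\G_E$ is contained in the closure of the set of products $(g_1h_1)(g_2h_2)(g_3h_3)$, where $h_1,h_3\in\G_{23}\cap\G_E$ and $h_2\in\G_{12}\cap\G_E$.
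\end{enumerate}
\end{lem}

\begin{proof}
1. Let $g\in\V(m,2^{-l-3m})$ and $D=\{x\mid\omega_m(gx)\neq\omega_m(x)\}$. For every $m$-cell $U$, the map $g$ sends $U\setminus D$ onto $U\setminus gD$. Hence $\mu(U\cap D)=\mu(U\cap gD)$, and there is $k\in\K_m$ which agrees with $g$ outside $D$. Thus $k^{-1}g\in\G_D$.

Since $\mu(U\cap D)<2^{-l-3m}=\mu(U\cap E)$ for every $U$, there is $k'\in\K_m$ with $k'D\subseteq E$. Then $k'k^{-1}g(k')^{-1}\in\G_E$, which gives $g\in\K_m\G_E\K_m$.

2. The set $E$ has the form $X_1\times E_2\times X_3$ and is preserved by $g_1,g_2,g_3$. The admissible elements $g_jh_j$ agree with $g_j$ outside $E$. Their restrictions to $E$ range over all of $\id\times\Aut(E_2\times X_3)$ for $j=1,3$, and over all of $\Aut(X_1\times E_2)\times\id$ for $j=2$. The conclusion follows from Lemma \ref{dense}, applied to $X_1\times E_2\times X_3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bg}]
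Let $\mathcal H_1,\ldots,\mathcal H_{13}$ be the sequence of groups
$$\G_{23},\G_{12},\G_{23},\G_{12},\G_{23};\qquad\G_{23},\G_{12},\G_{23};\qquad\G_{23},\G_{12},\G_{23},\G_{12},\G_{23}.$$
Consider the Polish space $\mathcal H=\prod_j\mathcal H_j$ and the continuous map $\Pi:\mathcal H\rightarrow\G$ given by multiplication. Its image is $\Sigma=\G_{23}(\G_{12}\G_{23})^5$, which is dense by Lemma \ref{dense}.

\begin{claim}\label{interior}
For every nonempty open set $\mathcal U\subseteq\mathcal H$, the closure of $\Pi(\mathcal U)$ has nonempty interior.
\end{claim}

\noindent\emph{Proof of Claim \ref{interior}.} We can find $m\geq1$, $\varepsilon>0$ and elements $g_j\in\mathcal H_j$ of level $m$ such that
$$\prod_{j=1}^{13}g_j\big(\mathcal H_j\cap\V(m,\varepsilon)\big)\subseteq\mathcal U.$$
Choose $l$ with $2^{-l}<\varepsilon$ and let $E$ be as in Lemma \ref{leak}. Then both $\K_m$ and $\G_E$ are contained in $\V(m,\varepsilon)$.

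Put $\gamma_1=g_1\cdots g_5$, $\gamma_2=g_6g_7g_8$ and $\gamma_3=g_9\cdots g_{13}$. Apply Lemma \ref{control} to the first five and the last five factors, and Lemma \ref{leak} (2) to the middle three. Since multiplication is continuous, we get
$$\overline{\Pi(\mathcal U)}\supseteq(\gamma_1\K_m)(\gamma_2\G_E)(\gamma_3\K_m)=\gamma_1\gamma_2\gamma_3\,\K_m\G_E\K_m.$$
The equality holds because elements of level $m$ normalize both $\K_m$ and $\G_E$. By Lemma \ref{leak} (1), the right-hand side has nonempty interior. \hfill$\blacksquare$

\medskip
Let $\mathcal O\subseteq\G$ be nonempty and open. Suppose that $\Sigma\cap\mathcal O$ is covered by countably many closed nowhere dense sets $F_n$. Then the closed sets $\Pi^{-1}(F_n)$ cover the nonempty open set $\Pi^{-1}(\mathcal O)$. By Baire's theorem, one of them contains a nonempty open set $\mathcal U$. Hence $\overline{\Pi(\mathcal U)}\subseteq F_n$, contradicting Claim \ref{interior}.

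Thus $\Sigma$ is non-meager in every nonempty open set. Being analytic, it has the Baire property, and so it is comeager \cite[21.6 and 8.26]{Kec95}. For each $g\in\G$, the comeager sets $g\Sigma$ and $\Sigma$ intersect. As $\Sigma^{-1}=\Sigma$, we conclude that $\G=\Sigma\Sigma=\G_{23}(\G_{12}\G_{23})^{10}$.
\end{proof}

\section{Extension of actions to a property (T) group}\label{Sec:T}

In this section we prove Theorem \ref{A}. Fix a non-elementary hyperbolic group $H$ with property (T), for instance a uniform lattice in ${\rm Sp}(2,1)$. Applying Theorem \ref{WR} to the base
$$A=H\times\F_2,$$
we obtain an infinite group $B$, a group $W\in\WR(A,B)$ and an epimorphism $q:H\rightarrow W$. Note that $A$ surjects onto $W$.

Let $B^*$ be the set of finite words in the alphabet $B$, including the empty word. Consider the compact abelian groups
$$C=(\Z/2\Z)^\N,\qquad Y=C^{\Z\times\Z},\qquad K=Y^{B^*}.$$
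Each is a countably infinite power of $\Z/2\Z$, and we fix a topological group isomorphism $C\cong K$. Sorting the nonempty words by their first letter gives an identification
\begin{equation}\label{selfsim}
K=Y\times K^B.
\end{equation}

Suppose that $s,t$ are continuous endomorphisms of $K$ with $ts=1$, so that $K=sK\oplus\ker t$. For $\theta\in\Aut(K)$, we let $\theta^{(s,t)}\in\Aut(K)$ act as $\theta$ on the first summand and trivially on the second:
$$\theta^{(s,t)}(sx+z)=s\theta(x)+z\qquad(x\in K,\ z\in\ker t).$$
Here, as before, $\Aut(K)$ consists of all measure preserving transformations.

We use three such pairs. Fix distinct elements $b_0,b_1\in B$.
\begin{enumerate}
\item For $a=0,1$, let $s_a$ and $t_a$ be the inclusion of, and the projection onto, the copy of $K$ with index $b_a$ in \eqref{selfsim}. Then $t_0s_1=t_1s_0=0$.
\item Let $s_2$ and $t_2$ be the inclusion of, and the projection onto, the copy of $C\cong K$ indexed by the one-letter word $b_0$ and by $(0,0)\in\Z\times\Z$.
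\end{enumerate}

\begin{prop}\label{ss}
There are maps $j_0,j_1:H\rightarrow H$ and a sequence $(h_n)$ in $H$ with the following property. For every sequence $\psi=(\psi_n)$ in $\Aut(K)$, there is a homomorphism $\beta_\psi:H\rightarrow\Aut(K)$ such that:
\begin{enumerate}
\item $\beta_\psi(j_a(h))=\beta_\psi(h)^{(s_a,t_a)}$ for all $h\in H$ and $a=0,1$;
\item $\beta_\psi(h_n)=\psi_n^{(s_2,t_2)}$ for all $n$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\iota_b$ and $w_n$ be given by Lemmas \ref{induce} and \ref{neumann}. Choose $j_a(h)\in H$ and $h_n\in H$ such that
$$q(j_a(h))=\iota_{b_a}(h,e),\qquad q(h_n)=\iota_{b_0}(e,w_n).$$
These choices do not involve $\psi$.

Given $\psi$, view it as a sequence in $\Aut(C)$ and let $\F_2\ca Y$ be the action from Lemma \ref{neumann}. We define actions of $A$ on spaces $K_d$ recursively. Let $K_0=Y$, with $(h,f)\cdot y=f\cdot y$. Given $A\ca K_d$, Lemma \ref{induce} provides $W\ca K_d^B$. Put $K_{d+1}=Y\times K_d^B$ and
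\begin{equation}\label{rec}
(h,f)\cdot(y,z)=(f\cdot y,\ q(h)\cdot z)\qquad(h\in H,\ f\in\F_2).
\end{equation}

The space $K_d$ is the product of copies of $Y$ over the words of length at most $d$. The projection $K_1\rightarrow K_0$ is $A$-equivariant. By Lemma \ref{induce} (2) and induction, so is every projection $K_{d+1}\rightarrow K_d$. We thus obtain a p.m.p.\ action $\beta$ of $A$ on the inverse limit $K$. It satisfies \eqref{rec} with respect to \eqref{selfsim}, where $W\ca K^B$ is the action that Lemma \ref{induce} assigns to $\beta$ itself.

Set $\beta_\psi(h)=\beta(h,e)$. By \eqref{rec} and Lemma \ref{induce} (1), we have
$$\beta_\psi(j_a(h))=\beta(h,e)^{(s_a,t_a)},\qquad\beta_\psi(h_n)=\beta(e,w_n)^{(s_0,t_0)}.$$
The first formula is (1). By \eqref{rec} and Lemma \ref{neumann}, $\beta(e,w_n)$ acts as $\psi_n$ on the copy of $C$ indexed by the empty word and $(0,0)$, and it fixes all other coordinates. So the second formula gives (2).
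\end{proof}

Now let $X=K^3$. For $\theta\in\Aut(K)$, denote by $\theta_{[i]}\in\Aut(X)$ the transformation applying $\theta$ to the $i$-th coordinate only. Let $R$ be the unital ring of continuous endomorphisms of $K$ generated by $s_0,s_1,s_2,t_0,t_1,t_2$, and put
$$\Lambda=\EL_3(R)\subseteq\Aut(X).$$
Here $e_{ij}(r)$ replaces $x_i$ by $x_i+rx_j$.

For $s,t\in R$ with $ts=1$, let $\varsigma_{ij}(s,t)=e_{ij}(s)e_{ji}(t)e_{ij}(s)\in\Lambda$. Since $K$ has exponent $2$, this element acts on the coordinates $(x_i,x_j)$ by
$$(sx+z,\ x_j)\mapsto(sx_j+z,\ x)\qquad(x\in K,\ z\in\ker t).$$
In particular it is an involution, and
\begin{equation}\label{swap}
\varsigma_{ij}(s,t)\,\theta_{[j]}\,\varsigma_{ij}(s,t)=(\theta^{(s,t)})_{[i]}\qquad\text{for all }\theta\in\Aut(K).
\end{equation}

For each sequence $\psi$ in $\Aut(K)$, let $\alpha_\psi:\Lambda\ast H\rightarrow\Aut(X)$ be the homomorphism which is the inclusion on $\Lambda$ and sends $h\in H$ to $\beta_\psi(h)_{[1]}$. Define
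$$G_0=(\Lambda\ast H)\Big/\bigcap_\psi\ker\alpha_\psi.$$
We regard $\Lambda$ as a subgroup of $G_0$, and denote by $P$ the image of $H$. Every $\alpha_\psi$ descends to $G_0$. An identity holds in $G_0$ if and only if it holds after applying each $\alpha_\psi$.

\begin{prop}\label{T}
The group $G_0$ has property (T).
\end{prop}

\begin{proof}
The group $P$ is a quotient of $H$, so it has property (T). The group $\Lambda$ has property (T) by Theorem \ref{facts} (1). We check the other hypotheses of Lemma \ref{criterion}, with
$$\lambda_a=\varsigma_{12}(s_a,t_a)\,\varsigma_{12}(1,1)\qquad(a=0,1).$$
By \eqref{swap} and Proposition \ref{ss} (1), for every $h\in H$ and every $\psi$ we have
\begin{equation}\label{compress}
\alpha_\psi(\lambda_ah\lambda_a^{-1})=\big(\beta_\psi(h)^{(s_a,t_a)}\big)_{[1]}=\alpha_\psi(j_a(h)).
\end{equation}
Hence $P_a=\lambda_aP\lambda_a^{-1}$ is contained in $P$.

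Formula \eqref{compress} shows that $\alpha_\psi(P_a)$ acts only on the summand $s_aK$ of the first coordinate. Consequently, $P_a$ commutes with the following elements, where $j\in\{2,3\}$:
\begin{enumerate}
\item $e_{23}(r)$ and $e_{32}(r)$, for all $r\in R$;
\item $e_{1j}(r)$, whenever $t_ar=0$;
\item $e_{j1}(r)$, whenever $rs_a=0$.
\end{enumerate}
Put $p=s_0t_0$. Then $t_0(1-p)=t_1p=0$ and $(1-p)s_0=ps_1=0$. For every $r\in R$ we have
$$e_{1j}(r)=e_{1j}((1-p)r)\,e_{1j}(pr),\qquad e_{j1}(r)=e_{j1}(r(1-p))\,e_{j1}(rp).$$
In both products, the first factor centralizes $P_0$ and the second centralizes $P_1$. So the two centralizers generate $\Lambda$, and Lemma \ref{criterion} applies.
\end{proof}

\begin{prop}\label{universal}
There is a sequence $(g_n)$ in $G_0$ such that, for every sequence $(\varphi_n)$ in $\Aut(X)$, there is $\psi$ with $\alpha_\psi(g_n)=\varphi_n$ for all $n$.
\end{prop}

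\begin{proof}
Let $\G_{12},\G_{23}\subseteq\Aut(K^3)$ be as in Section \ref{Sec:bg}, and put
$$\mathcal D=\{(\theta^{(s_2,t_2)})_{[1]}\mid\theta\in\Aut(K)\}.$$
The element $\varsigma_{31}(s_0,t_0)\varsigma_{32}(s_1,t_1)$ moves $x_1$ and $x_2$ into the summands $s_0K$ and $s_1K$ of the third coordinate. It therefore conjugates $\G_{12}$ into $\{\theta_{[3]}\mid\theta\in\Aut(K)\}$. By \eqref{swap}, the element
$$\nu=\varsigma_{13}(s_2,t_2)\,\varsigma_{31}(s_0,t_0)\,\varsigma_{32}(s_1,t_1)\in\Lambda$$
satisfies $\nu\G_{12}\nu^{-1}\subseteq\mathcal D$. Moreover, $\varsigma_{13}(1,1)$ conjugates $\G_{23}$ onto $\G_{12}$.

For $1\leq k\leq21$, put $\nu_k=\nu$ if $k$ is even and $\nu_k=\nu\,\varsigma_{13}(1,1)$ if $k$ is odd. Re-index the sequences in Proposition \ref{ss} by the pairs $(n,k)\in\N\times\{1,\ldots,21\}$, and define
$$g_n=\prod_{k=1}^{21}\nu_k^{-1}h_{n,k}\,\nu_k\in G_0.$$

Let $(\varphi_n)$ be given. By Theorem \ref{bg}, we can write $\varphi_n=\varphi_{n,1}\cdots\varphi_{n,21}$, with $\varphi_{n,k}\in\G_{23}$ for odd $k$ and $\varphi_{n,k}\in\G_{12}$ for even $k$. Hence there are $\psi_{n,k}\in\Aut(K)$ such that
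$$\nu_k\varphi_{n,k}\nu_k^{-1}=\big(\psi_{n,k}^{(s_2,t_2)}\big)_{[1]}.$$
For $\psi=(\psi_{n,k})$, Proposition \ref{ss} (2) says that the right-hand side is $\alpha_\psi(h_{n,k})$. Therefore $\alpha_\psi(g_n)=\varphi_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Proposition \ref{T} and Theorem \ref{facts} (2), there is an epimorphism $G\rightarrow G_0$ from a torsion-free hyperbolic group $G$ with property (T). Lift the elements $g_n$ of Proposition \ref{universal} to $G$. Every non-atomic standard probability space is isomorphic to $K^3$, so the first assertion follows by composing $\alpha_\psi$ with this epimorphism.

For the last assertion, let $(\varphi_n)$ enumerate the given subgroup. Then $\alpha(G)$ contains it and has property (T).
\end{proof}

\section{Property (T) equivalence relations and their II$_1$ factors}

Let $\sS_\psi$ be the orbit equivalence relation of $\alpha_\psi(G_0)$ on $X=K^3$. Recall that the \emph{cost} of a p.m.p.\ equivalence relation is the infimum of $\sum_i\mu({\rm dom}\,\theta_i)$ over all countable families $(\theta_i)$ of partial isomorphisms generating it \cite{Gab00}. Relations with infinite classes have cost at least one, with equality for the hyperfinite ones. The next proof uses the familiar chain-commutation argument; see \cite{Gab00,KM04}.

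\begin{prop}\label{cost}
For every $\psi$, the relation $\sS_\psi$ has cost one.
\end{prop}

\begin{proof}
Suppose that a countable group $\Delta\subseteq\Aut(X)$ has infinite orbits and commutes with $\theta\in\Aut(X)$. By the marker lemma \cite[Lemma 6.7]{KM04}, there are sets $U$ of arbitrarily small measure which meet almost every $\Delta$-orbit. If $\delta\in\Delta$ and $\delta x\in U$, then $\theta x=\delta^{-1}\theta\delta x$. So $\Delta$ and $\theta|_U$ generate the same relation as $\Delta$ and $\theta$. It follows that we can adjoin countably many transformations commuting with $\Delta$, to any relation containing the $\Delta$-orbits, at arbitrarily small total cost.

Put $\Delta_{ij}=\{e_{ij}(r)\mid r\in R\}$. For almost every $x\in K$, the elements $t_0^kx$, $k\geq1$, are pairwise distinct, because their $Y$-components in \eqref{selfsim} are distinct coordinates of $x$. Hence every $\Delta_{ij}$ has infinite orbits. The group $\Delta_{23}$ is locally finite, so its orbit relation is hyperfinite and has cost one.

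We now adjoin $\alpha_\psi(P)$, $\Delta_{13}$ and $\Delta_{21}$, all of which commute with $\Delta_{23}$. Next we adjoin $\Delta_{12}$, which commutes with $\Delta_{13}$. Finally we adjoin $\Delta_{32}$ and $\Delta_{31}$, which commute with $\Delta_{12}$ and $\Delta_{21}$, respectively. These groups generate $\alpha_\psi(G_0)$, so the cost of $\sS_\psi$ is one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Identify the given space with $X=K^3$. By \cite{FM77}, $\sR$ is the orbit relation of a countable subgroup of $\Aut(X)$. Fix also a measure space isomorphism $X\cong\mathbb T^3$, and use it to let $\SL_3(\Z)$ act ergodically on $X$. By Proposition \ref{universal}, there is $\psi$ such that $\alpha_\psi(G_0)$ contains both of these groups.

Put $\sS=\sS_\psi$. Then $\sS$ contains $\sR$, is ergodic, and has cost one by Proposition \ref{cost}. The II$_1$ factor $\M=\L(\sS)$ is generated by its Cartan subalgebra $L^\infty(X)$ and the canonical unitaries $u_\theta$, $\theta\in\alpha_\psi(G_0)$. The characters of $\mathbb T^3$ and the unitaries $u_\theta$, $\theta\in\SL_3(\Z)$, define a homomorphism
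$$\rho:\Z^3\rtimes\SL_3(\Z)\rightarrow\mathscr U(\M)\qquad\text{with}\qquad\rho(\Z^3)''=L^\infty(X).$$
The group $\Z^3\rtimes\SL_3(\Z)$ has property (T) \cite[Corollary 1.4.16]{BHV08}, and so does $G_0$, by Proposition \ref{T}.

Apply Theorem \ref{facts} (3) to the representations of these two groups by conjugation on Hilbert $\M$-bimodules. We obtain a finite set $F\subseteq\M$ and $\delta>0$ with the following property. If a unit vector $\xi$ in an $\M$-bimodule satisfies $\|x\xi-\xi x\|<\delta$ for all $x\in F$, then $\xi$ is within $1/4$ of a vector $\xi_1$ commuting with all $u_\theta$, and within $1/4$ of a vector commuting with $L^\infty(X)$.

Let $p$ be the projection onto the vectors commuting with $L^\infty(X)$. Since $u_\theta$ normalizes $L^\infty(X)$, conjugation by $u_\theta$ commutes with $p$. Hence $p\xi_1$ commutes with both $L^\infty(X)$ and all $u_\theta$, so it is $\M$-central. Moreover, $\|p\xi_1\|\geq\|p\xi\|-1/4\geq1/2$. This shows that $\M$ has property (T) in the sense of \cite{CJ85}. In turn, this implies that $\sS$ has property (T) in the sense of \cite{Zim81}; see \cite[Section 2.3]{CDI23}.

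Finally, $L^\infty(X)$ is a Cartan subalgebra of both $\L(\sR)$ and $\M$. So $\L(\sR)'\cap\M$ is contained in $L^\infty(X)$ and consists of the $\sR$-invariant functions. If $\sR$ is ergodic, this algebra is $\mathbb C1$.
\end{proof}

\end{document}
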